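# The largest eigenvalues of a Wigner matrix with an arbitrary deformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be a Wigner matrix with four moments and let $A$ be any deterministic Hermitian matrix, with no condition on its rank, norm, spectrum or eigenvectors. We find the location and scale of the largest eigenvalue of $A+W$, and a necessary and sufficient condition on $A$ for its fluctuations to be universal. We also classify the universal limit laws. In particular, the Tracy–Widom law holds under a single Lindeberg-type condition on the spectrum of $A$.

## 1. Introduction

Capitaine, Donati-Martin and Féral [CDF] studied the outliers of $A+W$ when $A$ has fixed rank and its spikes are supported on $o(\sqrt N)$ coordinates. For a simple spike, they proved that the fluctuations are universal if and only if the eigenvector of the spike is delocalized. We answer the same question for every $A$.

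### 1.1 Previous results

*Finite rank, away from criticality.* The restrictions in [CDF] were relaxed in [PRS, RS]. Knowles and Yin [KY1, KY2] treated arbitrary eigenvectors for entries with subexponential tails, excluding a window of width about $N^{-1/3}$ around the Baik–Ben Arous–Péché (BBP) threshold.

*Finite rank, critical.* The Gaussian limits are due to Péché [P] and Bloemendal and Virág [BV]. Universality was proved for symmetric sub-Gaussian entries by Féral and Péché [FP] for the flat spike, and by Liu and Zou [LZ] for general spikes. Kwak [K] recently obtained a related operator limit for the undeformed matrix, tridiagonalized from any deterministic vector.

*Large rank.* Tracy–Widom universality is known at regular square-root edges [LS, KY3, AEKS, LaY]. For the GUE, growing multiplicities and outliers of full-rank deformations are treated in [P, CP], and Airy-type processes with infinitely many spike parameters are studied in [D].

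*Arbitrary $A$.* Cipolloni, Erdős and Henheik [CEH] proved local laws with $N^\epsilon$ losses for any $A$ of polynomial norm, assuming all moments. To my knowledge, no distributional result was known in this generality, even for the GOE.

### 1.2 Setting

All matrices are real symmetric ($\iota=1$) or all are complex Hermitian ($\iota=0$). We write $\|\cdot\|_p$ for the $\ell^p$ norm of a vector and the Schatten norm of a matrix, $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ for the operator norm. We set $\langle B\rangle=N^{-1}\operatorname{Tr}B$. Eigenvalues are listed in decreasing order.

A *Wigner matrix* is $W=N^{-1/2}(x_{ij})$ with independent centered entries for $i\le j$. For $i<j$ we require $\mathbb E|x_{ij}|^2=1$, and also $\mathbb Ex_{ij}^2=0$ in the complex case. We assume that the variables $|x_{ij}|^4$ ($i<j$) and $x_{ii}^2$ are uniformly integrable over $i,j,N$. By [LY], the exponent four cannot be lowered even for $A=0$. We write $X_n$ for the $n\times n$ GOE or GUE matrix with off-diagonal variance one, and $W^G=N^{-1/2}X_N$.

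Let $A=A_N$ be deterministic, with eigenvalues $a_i$. Let $\omega_*>a_1$ be the unique solution of $\langle(\omega_*-A)^{-2}\rangle=1$, and put
$$M_*=(\omega_*-A)^{-1},\qquad E_*=\omega_*+\langle M_*\rangle,\qquad \gamma=\frac{\|M_*\|_3}{N},$$
$$P=\frac{M_*^2}{N},\qquad \varrho=\max_iP_{ii},\qquad q_i(A)=\frac{(\omega_*-a_i)^{-1}}{\|M_*\|_3}.$$
Then $N^{-2/3}\le\gamma\le N^{-1/2}$, $\operatorname{Tr}P=1$ and $\sum q_i^3=1$. For a Hermitian matrix $H$, set
$$\xi_k(H)=\frac{\lambda_k(H)-E_*}{\gamma},\qquad \xi(H)=(\xi_k(H))_{k\ge1}\in[-\infty,\infty]^{\mathbb N},$$
with $\xi_k=-\infty$ for $k>N$. We write $H\approx H'$ if $\mathbb Ef(\xi(H))-\mathbb Ef(\xi(H'))\to0$ for every continuous $f$ on this compact space.

Third moments enter through the deterministic Hermitian matrix
$$K_{ij}=N^{-3/2}\,\mathbb E\big[x_{ij}|x_{ij}|^2\big]\,(M_*)_{ii}(M_*)_{jj}\quad(i\ne j),\qquad K_{ii}=0. \tag{1.1}$$
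It vanishes for symmetrically distributed entries.

### 1.3 Results

In all the statements, $(A_N)$ is an arbitrary sequence and $W$ is any Wigner matrix.

**Theorem 1 (location and scale).** The sequence $\xi_1(A+W)$ is tight. The subsequential limits of $\xi_1(A+W^G)$ have no atoms.

**Theorem 2 (universality criterion).**

(a) If $\varrho\to0$, then $A+W\approx A+K+W^G$, and
$$\sup_{x\in\mathbb R}\big|\mathbb P(\lambda_1(A+W)\le x)-\mathbb P(\lambda_1(A+K+W^G)\le x)\big|\to0 .$$

(b) If $\|P\|\to0$, both conclusions hold with $K$ replaced by $0$.

(c) If $\varrho\not\to0$, then $A+W\not\approx A+K+W^G$ whenever the $x_{ii}$ have a fixed law with $\mathbb E\exp(c(x_{ii})_+^2)=\infty$ for all $c>0$. Symmetric Laplace entries are an example.

(d) Let $W'$ be a Wigner matrix whose moments match those of $W$ up to order four off the diagonal and order two on it. Suppose that, for some $\eta_N\to0$, the entries $x'_{ij}$ and $x_{ij}$ have the same law whenever $P_{ii},P_{jj}\ge\eta_N$. Then $A+W\approx A+W'$.

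Thus $\varrho\to0$ is necessary and sufficient for universality over the Wigner class. For $A=avv^*$ with $a>1$ fixed and $|v|=1$, this condition is $\|v\|_\infty\to0$, the criterion of [CDF]. Part (d) says that, beyond four moments, non-universality comes from a block of at most $1/\eta_N$ indices.

To describe the limits we use the following result [BV, Theorem 1.2]. Fix $J\ge0$ and let $D=\operatorname{diag}(d_1,\dots,d_J,0,\dots,0)$ with $n^{1/3}(1-d_j)\to v_j\in\mathbb R$. Then
$$\Big(n^{1/6}\big(\lambda_k(X_n+\sqrt nD)-2\sqrt n\big)\Big)_{k\ge1}\Rightarrow\mathsf A^v, \tag{1.2}$$
where the law of $\mathsf A^v$ depends only on $v$ and the symmetry class. For $J=0$ it is the Airy point process.

Let $\mathcal Q=\{q_1\ge q_2\ge\dots\ge0:\sum q_i^3\le1\}$. This set is compact in the supremum norm.

**Theorem 3 (all universal limits).** In each symmetry class there is a weakly continuous family of laws $(\nu_q)_{q\in\mathcal Q}$ such that $q(A_N)\to q$ implies $\xi(A+W^G)\Rightarrow\nu_q$. Every $q\in\mathcal Q$ occurs as such a limit.

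Suppose $q$ has $J<\infty$ nonzero entries, and put $s_p=\sum q_j^p$ and $\sigma=(1-s_3)^{1/3}$.

(i) If $\sigma>0$, then $\nu_q$ is the law of $\sigma\mathsf A^v-s_1-s_2^2/(4\sigma^3)$, where $v_j=\sigma/q_j-s_2/(2\sigma^2)$.

(ii) If $\sigma=0$, then $\nu_q$ is the law of the eigenvalues of $\sqrt{s_2}X_J-s_2\operatorname{diag}(1/q_j)-s_1$, followed by $-\infty$.

By Theorem 2, the same limits hold for $A+W$ if $\|P\|\to0$, or if $\varrho\to0$ and $K=0$.

**Corollary 4.** (a) Suppose that
$$\frac{(\omega_*-a_1)^{-3}}{\sum_i(\omega_*-a_i)^{-3}}\to0 .$$
Then $\xi(A+W)$ converges to the Airy point process. In particular, $\xi_1(A+W)$ converges to the Tracy–Widom law.

(b) If $A$ has rank $o(N)$ and $a_1\le1+o(1)$, then $A+W\approx A+W^G$. In particular, the critical BBP laws hold for all Wigner matrices and all spike eigenvectors.

The hypothesis of (a) holds if $N^{1/3}(\omega_*-a_1)\to\infty$. It also holds whenever the multiplicity of $a_1$ tends to infinity, however slowly, whatever the rest of $A$ is.

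*Proof of the corollary.* Since $\|P\|\le q_1^2$, part (a) follows from Theorems 2(b) and 3. For (b), suppose $\|P\|\ge c>0$ along a subsequence. Then $0<\omega_*\le1+o(1)$. The zero eigenvalues among $a_2,\dots,a_N$ therefore contribute at least $1-o(1)$ to $\operatorname{Tr}P=1$, a contradiction. So Theorem 2(b) applies. ∎

### 1.4 Method

We use the resolvent at one real point just outside the spectrum. Section 2 controls it in the Gaussian case by the method of characteristics, which goes back to Pastur; see [SW, AH].

Section 3 is a Lindeberg comparison in the tradition of [TV, EYY], using the interpolation of [KY3]. Its new ingredient is a cutoff whose derivatives are controlled by the cutoff itself. This replaces the local law and avoids all $N^\epsilon$ losses.

Section 5 compares different Gaussian models by moving the spectrum of $A$. A different deformation of the spectrum was used at regular edges in [LS].

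Unless indicated otherwise, constants do not depend on $N$, on $A$, or on the parameter $L$ introduced next.

## 2. The Gaussian model

Put $\delta=1/\|M_*\|_3=1/(N\gamma)$ and $r=\|q(A)\|_2\ge1$, so that $r^2=N\delta^2=\delta/\gamma$. For $L\ge27$ define
$$\omega=\omega_*+L\delta,\qquad M=(\omega-A)^{-1},\qquad E=\omega+\langle M\rangle,\qquad \Delta=(E-E_*)/\gamma,$$
$$\kappa=1-\langle M^2\rangle,\qquad \mu=\|M\|_3,\qquad \psi=(N\kappa)^{-1/2},\qquad\theta=\mu\psi .$$
For $H<E$ we write $R=(E-H)^{-1}$ and $S=R-M$.

**Lemma 2.1.** We have $M_*/(2L)\le M\le M_*$, $\|M\|\le\sqrt N/L$, and
$$\frac1{2r^2}\le\kappa\le\frac{2L}{r^2},\qquad\theta\le L^{-1/3},\qquad\frac{L-1}2\le\Delta\le L^2 .$$

*Proof.* The first two claims follow from $M^{-1}=M_*^{-1}+L\delta$, $\|M_*\|\le1/\delta$ and $\delta\ge N^{-1/2}$. Next,
$$\kappa=\langle M_*^2-M^2\rangle=L\delta\langle MM_*(M+M_*)\rangle .$$
This gives the upper bound on $\kappa$ for all $L\ge0$ and the lower bound for all $L\ge1$. Integrating $dE/d\omega=\kappa$ gives the bounds on $\Delta$.

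The identity also gives $N\kappa\ge2L\delta\mu^3$, so $\theta^2\le(2L\delta\mu)^{-1}$. The lower bound on $\kappa$ gives $\theta^2\le2(\delta\mu)^2$. Multiplying the square of the first bound by the second yields $\theta^6\le L^{-2}$. ∎

**Proposition 2.2.** Let $H=A+W^G$. There is an event $\Omega$ with $\mathbb P(\Omega^c)\le C\theta^2$ on which
$$H<E,\qquad\operatorname{Tr}R^2\asymp N(1-\kappa)/\kappa,\qquad\operatorname{Tr}R^3\asymp\mu^3/\kappa^3. \tag{2.1}$$
Moreover, for all $p<\infty$ and all deterministic vectors $x,y$,
$$\|\mathbf 1_\Omega\, x^*Sy\|_{L^p}\le C_p\,\psi\,|Mx|\,|My|. \tag{2.2}$$

*Proof.* Let $B_t$ be a matrix Brownian motion with $B_1=W^G$. It satisfies $dB\,Y\,dB=(\langle Y\rangle+\iota Y^T/N)\,dt$, and the quadratic variation of $\operatorname{Tr}(Y\,dB)$ is at most $2\|Y\|_2^2\,dt/N$.

Set $G=(z_t-A-B_t)^{-1}$ and $g_k=\langle G^k\rangle$, where $z_0=\omega$ and $\dot z_t=g_1$. This defines a positive matrix $G$ for as long as its norm stays finite. Itô's formula gives
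$$dG=G\,dB\,G+\tfrac\iota NG^3dt,$$
$$d(G^2)=G\,dB\,G^2+G^2\,dB\,G+\big(g_2G^2+\tfrac{3\iota}NG^4\big)dt,$$
$$dg_3=3\langle G^4dB\rangle+\big(3g_2g_3+\tfrac{6\iota}Ng_5\big)dt .$$
Define
$$I_t=\exp\int_0^tg_2,\qquad U=\frac{1-(1-t)g_2}{I},\qquad V=z_t+(1-t)g_1 .$$
Then $U_0=\kappa$, $V_0=E$, and
$$dU=-\frac{1-t}{I}\Big(2\langle G^3dB\rangle+\tfrac{3\iota}Ng_4\,dt\Big),\qquad dV=(1-t)\Big(\langle G^2dB\rangle+\tfrac\iota Ng_3\,dt\Big).$$

Stop at the first time $\tau$ at which one of $U$, $g_2/I$, $g_3/I^3$ has doubled or halved, or at time $1$ if that comes first. Put $\kappa_t=\kappa+(1-t)(1-\kappa)\ge1-t$, and note that $\int_0^1\kappa_t^{-2}dt=1/\kappa$. Since $1/I=U+(1-t)g_2/I$, for $t\le\tau$ we have
$$\kappa_t/2\le1/I_t\le2\kappa_t,\qquad\|G\|\le\|G\|_3\le3\mu/\kappa_t .$$
In particular there is no explosion up to time $\tau$.

Let $Z$ be any of $g_2/I$, $g_3/I^3$ and $|Gx|^2/I$. By the displayed equations, the drift and quadratic variation of $\log Z$ have densities bounded by $C\|G\|^2/N$. Their totals up to $\tau$ are therefore at most $C\theta^2$. Hence
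$$\|\log(Z_\tau/Z_0)\|_{L^2}\le C\theta,\qquad\Big\|\sup_{t\le\tau}\kappa_t|G_tx|^2\Big\|_{L^p}\le C_p|Mx|^2. \tag{2.3}$$

For $k\ge3$ we have $\operatorname{Tr}G^k\le(3\mu/\kappa_t)^k$. Consequently, up to time $\tau$:

- $U$ has quadratic variation at most $C\theta^6\kappa^2$ and total drift at most $C\theta^4\kappa$;
- $V$ has quadratic variation at most $C\theta^2(\mu/N)^2$ and total drift at most $C\theta^2\mu/N$.

Let $\Omega$ be the event that no doubling or halving occurs and that $|z_1-E|\le\mu/N$. Chebyshev's inequality gives $\mathbb P(\Omega^c)\le C\theta^2$. On $\Omega$ we have $|z_1-E|\,\|G_1\|\le3\theta^2\le1/3$. So $H<E$ and $G_1/2\le R\le2G_1$, which proves (2.1).

By the equation for $dG$, the Burkholder–Davis–Gundy inequality and (2.3),
$$\|x^*(G_\tau-M)y\|_{L^p}\le C_p(\psi+\mu\psi^2)|Mx||My| .$$
On $\Omega$ we also have $|x^*(R-G_1)y|\le2(\mu/N)|G_1x||G_1y|$, whose $L^p$ norm is at most $C_p\mu\psi^2|Mx||My|$. Since $\mu\psi\le1$, this proves (2.2). ∎

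**Lemma 2.3.** Theorem 1 holds for $W=W^G$.

*Proof.* On $\Omega$ we have $\xi_1\le L^2$ and
$$\|R\|\ge\frac{\operatorname{Tr}R^3}{\operatorname{Tr}R^2}\ge\frac{c\mu^3}{N\kappa^2}\ge\frac c{L^5\gamma}.$$
So $\xi_1\ge-CL^5$ on $\Omega$, and tightness follows.

To exclude atoms we use a symmetric perturbation, as in proofs of the Mermin–Wagner theorem. By (2.1), there is an absolute constant $C_0$ such that, on $\Omega$, the matrix $H$ lies in
$$\mathcal O=\{H<E:\ \gamma\|R\|_2<C_0\}.$$
For $|t|\le(2C_0^2)^{-1}$, let $T_tH=H+t\gamma^2R$. This map applies a strictly increasing function to the eigenvalues, so it is injective on $\mathcal O$.

Its differential is $1+t\mathcal K$, where $\mathcal KY=\gamma^2RYR$ and $\operatorname{Tr}\mathcal K^2\le C_0^4$. Hence the Jacobians of $T_t$ and $T_{-t}$ have product at least $3/4$. Since $N\gamma^2\le1$, the density $\mathsf p(H)\propto\exp(-N\|H-A\|_2^2/(2+2\iota))$ satisfies
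$$\mathsf p(T_tH)\,\mathsf p(T_{-t}H)\ge c\,\mathsf p(H)^2\qquad\text{on }\mathcal O .$$
By Cauchy–Schwarz, every Borel set $\mathcal A\subset\mathcal O$ satisfies
$$\mathbb P(T_t\mathcal A)\ge\mathbb P(T_t\mathcal A)\,\mathbb P(T_{-t}\mathcal A)\ge c\,\mathbb P(\mathcal A)^2 .$$

Suppose a subsequential limit of $\xi_1$ has an atom of mass $m$ at $x$. Choose $L$ so that $\mathbb P(\Omega^c)<m/2$ and $\Delta>x+1$, and pass to a subsequence along which $\Delta$ converges. Take $\mathcal A=\mathcal O\cap\{|\xi_1-x|<\eta\}$, and let $N\to\infty$ and then $\eta\to0$. For every admissible $t$, the limit has an atom of mass at least $cm^2/4$ at $x+t/(\lim\Delta-x)$. This is impossible. ∎

Define $K_L$ by (1.1) with $M$ in place of $M_*$. Both $K$ and $K_L$ have Hilbert–Schmidt norm at most $CN^{-1/2}$. The corresponding Gaussian likelihood ratios are thus bounded in $L^2$. So for $K'\in\{K,K_L\}$ and every Borel set $\mathcal A$,
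$$\mathbb P(W^G+K'\in\mathcal A)\le C\,\mathbb P(W^G\in\mathcal A)^{1/2}. \tag{2.4}$$
Also $0\le(M_*-M)_{ii}\le L\delta NP_{ii}$, and Jensen's inequality gives $\sum P_{ii}^{3/2}\le\operatorname{Tr}P^{3/2}=r^{-3}$. Therefore
$$d_{TV}(W^G+K,\,W^G+K_L)\le C\sqrt N\|K-K_L\|_2\le CLr\Big(\sum_iP_{ii}^2\Big)^{1/2}\le CL\varrho^{1/4}. \tag{2.5}$$

## 3. The comparison

Set
$$w_i=|Me_i|,\qquad\Lambda=\|w\|_3,\qquad\Gamma=N/\mu,\qquad\varepsilon=\Lambda/\sqrt N .$$
Jensen's inequality gives $\Lambda\le\mu$, and we have $w_i^2\le NP_{ii}$. Hence
$$\|w\|_2^2\le N,\qquad\Lambda\le\sqrt N\le\Gamma,\qquad\Lambda\Gamma\le N,\qquad\varepsilon\le\min(\theta,\varrho^{1/6}). \tag{3.1}$$

For $H<E$, define $p_k=\operatorname{Tr}(R/\Gamma)^k$ and the cutoff variable
$$\Xi=\sum_{l,m}\frac{|S_{lm}|^6}{(w_lw_m)^3}+\sum_l\frac{S_{ll}^4}{w_l^4}+\sum_l\frac{|Se_l|^6}{(\Gamma w_l)^3}+p_2. \tag{3.2}$$
In the Gaussian model, Proposition 2.2 bounds the expectations on $\Omega$ of the four terms by constant multiples of $\psi^6\Lambda^6$, $\psi^4\Lambda^4$, $(\psi^2\mu\Lambda)^3$ and $\theta^2$, respectively. Thus
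$$\mathbb E[\Xi(A+W^G);\Omega]\le C\theta^2. \tag{3.3}$$

Call $\Phi$ *admissible* if
$$\Phi(H)=F(\Xi,p_3,\dots,p_d)\,\mathbf 1_{H<E},$$
where $F$ is smooth and vanishes when its first argument is at least $1$. Such a function is smooth on all Hermitian matrices, because $\Xi\to\infty$ as $\lambda_1(H)\uparrow E$.

Let $\varpi(t)$ be the supremum of the quantities $\mathbb E|x_{ij}|^4\min(1,t|x_{ij}|)$ for $i<j$ and $\mathbb Ex_{ii}^2\min(1,t|x_{ii}|)$. By uniform integrability, $\varpi(t)\to0$ as $t\to0$.

**Proposition 3.1.** For admissible $\Phi$,
$$\big|\mathbb E\Phi(A+W)-\mathbb E\Phi(A+K_L+W^G)\big|\le C_F\big(\varepsilon^{1/2}+\varpi(\varepsilon)\big).$$
The constant depends only on $F$ and on the moment bounds for $W$.

The proof rests on two deterministic lemmas. Write $\Phi(H)=\Psi(R)$. A *direction of type $(a,b)$* is a matrix $R(ce_ae_b^*+\bar ce_be_a^*)R$ with $|c|\le1$. Define the convex set
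$$\mathcal Y=\{y\in[0,\infty)^N:\ \|y\|_2^2\le\Gamma,\ \|y\|_3^2\le\Lambda\}.$$

**Lemma 3.2.** Suppose $H<E$ and $\Xi\le1$. There is a probability measure $\mathfrak m$ on $\mathcal Y$, depending on $H$, with the following property. For $1\le n\le5$ and any directions $Y_s$ of types $(a_s,b_s)$,
$$|D^n\Psi[Y_1,\dots,Y_n]|\le C_F\prod_s\sqrt{w_{a_s}w_{b_s}}, \tag{3.4}$$
$$|D^n\Psi[Y_1,\dots,Y_n]|\le C_F\int\prod_sy_{a_s}y_{b_s}\,\mathfrak m(dy). \tag{3.5}$$

*Proof.* Put
$$v_{la}=\frac{|R_{la}|}{\sqrt{w_l}},\qquad y^0_a=\frac{|Re_a|}{\sqrt\Gamma},\qquad t_l=\frac{|Re_l|}{\sqrt{\Gamma w_l}}+\frac{\|Re_l\|_3}{\sqrt{\Lambda w_l}} .$$
By construction, $v_{la}=t_ly^l_a$ for a vector $y^l\in\mathcal Y$. We claim that
$$\|v_{\cdot a}\|_6\le2\sqrt{w_a},\qquad\|t\|_6\le4,\qquad y^0_a\le4\sqrt{w_a},\qquad y^0/4\in\mathcal Y. \tag{3.6}$$

Split $R=M+S$. Since $|M_{la}|\le w_l$, we have
$$\sum_l|M_{la}|^6/w_l^3\le\sum_l|M_{la}|^3\le w_a^3 .$$
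The first sum in (3.2) gives the same bound for $S$. This proves the first claim.

The contribution of $M$ to $t_l$ is at most $2\sqrt{w_l/\Lambda}$, which has $\ell^6$ norm $2$. The two contributions of $S$ each have $\ell^6$ norm at most $1$. For the first, use the third sum in (3.2). For the second, use the first sum and Hölder's inequality in the form
$$\|Se_l\|_3^6\le\Lambda^3\sum_m|S_{ml}|^6/w_m^3 .$$
The last two claims in (3.6) follow from $y^0_l\le t_l\sqrt{w_l}$ and $\|y^0\|_2^2=\Gamma p_2$.

Both forms of bound, (3.4) and (3.5), are preserved by the chain rule. For (3.5), a sum is handled by mixing the measures. A product of at most five integrals is handled by replacing the integration variables by their average, which lies in $\mathcal Y$. It therefore suffices to treat each $p_k$ with $k\ge2$, and the three sums in (3.2).

Since $\|R/\Gamma\|_2\le1$, the $n$th derivative of $p_k$ is bounded by
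$$C_k\prod_s\|Y_s\|_2/\Gamma\le C_k'\prod_sy^0_{a_s}y^0_{b_s}.$$
By (3.6), this gives both bounds for $p_k$.

Each of the three sums has the form $\sum_\alpha|Z_\alpha|^p$, where $p\in\{4,6\}$ and $Z_\alpha$ is a scalar or Euclidean vector that is affine in $R$. Its $n$th derivative vanishes for $n>p$. Otherwise it is at most $C\sum_\alpha|Z_\alpha|^{p-n}\prod_s|DZ_\alpha[Y_s]|$. For $Y$ of type $(a,b)$, the quantity $|DZ_\alpha[Y]|$ is bounded in the three cases by
$$v_{la}v_{mb}+v_{lb}v_{ma},\qquad2v_{la}v_{lb},\qquad v_{la}y^0_b+v_{lb}y^0_a .$$
By (3.6), each of these has $\ell^p$ norm in $\alpha$ at most $C\sqrt{w_aw_b}$. Hölder's inequality gives (3.4).

For (3.5), substitute $v_{la}=t_ly_a^l$. This gives $|DZ_\alpha[Y]|\le CT_\alpha\,\bar y^\alpha_a\bar y^\alpha_b$ with $\bar y^\alpha\in\mathcal Y$, where $T_\alpha$ equals $t_lt_m$, $t_l^2$ or $t_l$ in the three cases. In each case $\|T\|_p\le C$. So the weights $|Z_\alpha|^{p-n}T_\alpha^n$ have bounded sum, and they define the required measure. ∎

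For $i<j$ and $|x|=1$, let $\partial_{ij}$ denote the derivative in $H$ along $B=xe_ie_j^*+\bar xe_je_i^*$. For $i=j$, take $B=e_ie_i^*$. In the next lemma, every absolute value includes a supremum over $|x|=1$.

**Lemma 3.3.** At every Hermitian matrix $H$,
$$|\partial_{ij}^k\Phi|\le C_F(w_iw_j)^{k/2}\qquad(1\le k\le5), \tag{3.7}$$
$$N^{-2}\sum_{i<j}|\partial_{ij}^4\Phi|+N^{-1}\sum_i|\partial_{ii}^2\Phi|\le C_F\,\varepsilon, \tag{3.8}$$
$$N^{-3/2}\sum_{i<j}\big|\partial_{ij}^3\Phi-6M_{ii}M_{jj}\,\partial_{ij}\Phi\big|\le C_F\,\varepsilon^{1/2}. \tag{3.9}$$

*Proof.* We may assume that $H<E$ and $\Xi\le1$, since otherwise $\Phi$ vanishes near $H$. By (3.6), $|R_{ab}|\le2\sqrt{w_aw_b}$.

The matrix $\partial_{ij}^kR=k!\,R(BR)^k$ is therefore a linear combination of directions of types $(a,b)$ with $a,b\in\{i,j\}$. The coefficient of type $(a,b)$ is
$$O\big((w_iw_j)^{k/2}(w_aw_b)^{-1/2}\big).$$
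For $k=1$, only type $(i,j)$ occurs. The chain rule and (3.4) give (3.7).

*Proof of (3.8).* By (3.5), $|\partial_{ij}^4\Phi|$ is bounded by a constant times the $\mathfrak m$-integral of a sum of monomials
$$y_i^{\alpha}w_i^{2-\alpha/2}\,y_j^{\alpha'}w_j^{2-\alpha'/2},\qquad0\le\alpha,\alpha'\le4,\quad\alpha+\alpha'\ge2 .$$
For $y\in\mathcal Y$, Hölder's inequality gives
$$\sum_iy_i^\alpha w_i^{2-\alpha/2}\le\|y\|_4^\alpha N^{1-\alpha/4}\le N\varepsilon^{\alpha/2}.$$
This proves the off-diagonal bound. The diagonal derivative produces the monomials $y_i^4$ and $y_i^2w_i$, to which the same estimate applies.

*Proof of (3.9).* The entries of $BRB$ at $(i,i)$, $(j,j)$ and $(i,j)$ are $R_{jj}$, $R_{ii}$ and $x^2R_{ji}$. The entry of $BRBRB$ at $(i,j)$ is $xR_{ii}R_{jj}+x^3R_{ji}^2$. Its entry at $(i,i)$ has modulus at most $2R_{jj}|R_{ij}|$, and similarly at $(j,j)$.

After subtracting $6M_{ii}M_{jj}\partial_{ij}\Phi$, the bound (3.5) leaves the following monomials, up to exchanging $i$ and $j$:
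$$|R_{ij}|^k(y_iy_j)^{3-k}\ \ (k=0,1,2),\qquad y_i^3w_jy_j,\qquad y_i^2|R_{ij}|w_j,\qquad|S_{ii}|y_iw_jy_j .$$
We sum each over $i,j$, for a fixed $y\in\mathcal Y$.

1. Since $\|Re_l\|_3\le t_l\sqrt{\Lambda w_l}$, we have $\sum_{i,j}|R_{ij}|^3\le C\Lambda^3$. By Hölder's inequality, the first family sums to at most $C\Lambda^3=CN^{3/2}\varepsilon^3$.

2. The second monomial sums to at most $\Lambda^{3/2}\sqrt{N\Gamma}\le N^{3/2}\varepsilon$.

3. By Cauchy–Schwarz in $j$, the third sums to at most $\sqrt{N\Gamma}\sum_iy_i^2y^0_i\le CN^{3/2}\varepsilon$.

4. For the last, use $\sum_i(S_{ii}/w_i)^4\le1$ and $\|w\|_{12/5}^2\le\|w\|_2\|w\|_3$. Hölder's inequality with exponents $4$, $12/5$ and $3$ gives $\sum_i|S_{ii}|y_i\le N^{1/4}\Lambda$. The double sum is at most $N^{1/4}\Lambda\sqrt{N\Gamma}\le N^{3/2}\varepsilon^{1/2}$. ∎

*Proof of Proposition 3.1.* Form $W(t)$ by taking each upper-triangular entry, independently, from $W$ with probability $t$ and from $W^G$ otherwise. Let $H(t)=A+(1-t)K_L+W(t)$. Let $\phi_{ij}(x)$ be the value of $\Phi(H(t))$ when the $(i,j)$ entry of $W(t)$ is replaced by $x/\sqrt N$. With fresh independent copies $x_{ij}$ and $x^G_{ij}$ of the entries,
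$$\frac d{dt}\mathbb E\Phi(H(t))=-\mathbb E\,D\Phi[K_L]+\sum_{i\le j}\mathbb E\big[\phi_{ij}(x_{ij})-\phi_{ij}(x_{ij}^G)\big].$$

Put $h_{ij}=(w_iw_j/N)^{1/2}\le\varepsilon$. Then $\sum_{i,j}h_{ij}^4\le1$ and $\sum_ih_{ii}^2\le1$. By (3.7), $\|D^k\phi_{ij}\|_\infty\le C_Fh_{ij}^k$ for $1\le k\le5$.

For $i<j$, expand $\phi_{ij}$ at $0$ through order four. The remainder is at most $C_Fh_{ij}^4|x|^4\min(1,h_{ij}|x|)$, so the expected remainders sum to at most $C_F(\varpi(\varepsilon)+\varepsilon)$. The terms of order at most two cancel between the two ensembles, and the Gaussian third-order term vanishes.

In the remaining terms, move the base point of the derivatives from $0$ to the actual entry of $\sqrt NW(t)$. That entry is centered, has variance one, and is independent of the other entries. The cost in expectation is therefore $O(h_{ij}^5)$, both for the third and for the fourth derivative.

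All derivatives are now evaluated at the same matrix $H(t)$. By (3.8), the fourth-order terms sum to $O(\varepsilon)$. By (3.9) and the definition of $K_L$, the third-order terms sum to $\mathbb E\,D\Phi[K_L]+O(\varepsilon^{1/2})$. The main term cancels the first term of the derivative.

For $i=j$, expand through order two and move the base point in the same way. By (3.8), these terms contribute $O(\varepsilon+\varpi(\varepsilon))$ in total. Integrating over $t\in[0,1]$ finishes the proof. ∎

## 4. Proofs of Theorems 1 and 2

Fix a smooth function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. For every $h\in(0,1]$,
$$\lim_{L\to\infty}\inf_N\mathbb P(H<E,\ \Xi\le h)=1 \tag{4.1}$$
for each of the ensembles $H=A+K+W^G$, $A+K_L+W^G$ and $A+W$. For the first two, this follows from (3.3) and (2.4). For the third, apply Proposition 3.1 to $\chi(\Xi/h)$ and use $\varepsilon\le L^{-1/3}$.

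We also need an approximation fact. The set
$$\mathcal Z_C=\Big\{z_1\ge z_2\ge\dots\ge0:\ \sum z_j^2\le C\Big\}$$
is compact in the supremum norm. The power sums $\sum_jz_j^k$ with $k\ge3$ are continuous on it. They separate points, being the moments of the measure $\sum_jz_j^3\delta_{z_j}$. So the Stone–Weierstrass theorem applies to polynomials in these power sums.

**Lemma 4.1.** Suppose $H$ and $H'$ both satisfy (4.1). Suppose also that $\mathbb E\Phi(H)-\mathbb E\Phi(H')\to0$ for each fixed $L$ and $F$. Then $H\approx H'$.

*Proof.* When $\Xi\le1$, the eigenvalue sequence $z$ of $R/\Gamma$ lies in $\mathcal Z_1$. We have $\xi_k=\Delta-1/(cz_k)$, where $c=\gamma\Gamma\in[1,2L]$. Thus $f(\xi)$ is a continuous function of $(\Delta,c,z)\in[0,L^2]\times[1,2L]\times\mathcal Z_1$.

Approximate it uniformly by a polynomial in $\Delta,c,p_3,p_4,\dots$. Since $\Delta$ and $c$ are deterministic and bounded, the expectations of $\mathbf 1_{H<E}\,\chi(\Xi)f(\xi)$ in the two ensembles differ by $o(1)$. Let $L\to\infty$ and use (4.1). ∎

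**Proof of Theorem 2(a).** Here $\varepsilon\to0$ for each fixed $L$. Proposition 3.1, (2.5) and Lemma 4.1 give $A+W\approx A+K+W^G$. By Lemma 2.3 and (2.4), the sequence $\xi_1(A+K+W^G)$ is tight and its subsequential limits have no atoms. The uniform statement about distribution functions follows. ∎

**Proof of Theorem 2(b).** Since $1\le q_1r^2$ and $\|P\|=q_1^2/r^2$, the hypothesis implies $r\to\infty$. Let $H=A+W^G$, and write $K=\sum k_\alpha f_\alpha f_\alpha^*$ with $(f_\alpha)$ orthonormal. Then
$$\|R^{1/2}KR^{1/2}\|_2^2\le\sum_{\alpha,\beta}|k_\alpha k_\beta|\,|f_\alpha^*Rf_\beta|^2 .$$
By (2.2), the expectation of this quantity on $\Omega$ is at most
$$C\|M\|^2\|K\|_2^2+C\psi^2\big(\operatorname{Tr}|K|M^2\big)^2\le\frac{C(\mu^2+\psi^2\mu^4)}N\le\frac C{r^2}.$$
So, outside an event of probability $C\theta^2+o(1)$,
$$(1-o(1))(E-H)\le E-H-K\le(1+o(1))(E-H).$$
By the min–max principle, $\Delta-\xi_k(H+K)=(1+o(1))(\Delta-\xi_k(H))$ for all $k$. Letting $N\to\infty$ and then $L\to\infty$ gives $H+K\approx H$. Combine this with part (a) and Lemma 2.3. ∎

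**Proof of Theorem 2(d).** Replace the entries one at a time, and expand as in Proposition 3.1. All the Taylor terms cancel. Every entry whose law changes has $h_{ij}\le\eta_N^{1/4}$, so the remainders sum to $o(1)$. Apply Lemma 4.1. ∎

**Proof of Theorem 1.** It remains to prove tightness for general $W$, and it suffices to argue along subsequences. If $\varrho\to0$, tightness follows from the proof of Theorem 2(a).

Otherwise we may assume that $P_{ii}\ge\varrho_0>0$ for some $i=i_N$. Then $r\le\varrho_0^{-1/2}$. By Lemma 2.1,
$$w_i\ge\frac{\sqrt{\varrho_0N}}{2L},\qquad M_{ii}\ge\frac{w_i^2}{\|M\|}\ge\frac{\sqrt{\varrho_0}}2w_i .$$
Apply (4.1) with $h=(\sqrt{\varrho_0}/4)^4$. With probability tending to one as $L\to\infty$, uniformly in $N$,
$$H<E\qquad\text{and}\qquad R_{ii}\ge\frac{\varrho_0\sqrt N}{8L}. \tag{4.2}$$
On this event, $-8Lr/\varrho_0\le\xi_1\le L^2$. ∎

**Proof of Theorem 2(c).** Pass to a subsequence with $P_{ii}\ge\varrho_0$. Let $W^0$ be $W$ with $x_{ii}$ set to zero. It is again a Wigner matrix. So for large $L$, the resolvent $R^0$ of $A+W^0$ satisfies (4.2) with probability at least $1/2$.

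Suppose in addition that $x_{ii}\ge8L/\varrho_0$. The vector $u=R^0e_i$ then satisfies
$$u^*(E-A-W)u=R^0_{ii}-x_{ii}(R^0_{ii})^2/\sqrt N\le0 .$$
By independence,
$$\mathbb P\big(\xi_1(A+W)\ge(L-1)/2\big)\ge\tfrac12\,\mathbb P(x_{ii}\ge8L/\varrho_0).$$

On the other hand, $\xi_1(A+K+W^G)$ has bounded median and is a $Cr$-Lipschitz function of independent standard Gaussians. It therefore exceeds $(L-3)/2$ with probability at most $Ce^{-cL^2}$, where $c$ depends on $\varrho_0$. By the hypothesis on $x_{ii}$, the lower bound is strictly larger than this upper bound for some large $L$. Neither bound depends on $N$, so the two ensembles are not equivalent. ∎

## 5. Changing the deformation

For $r>0$ and $b\in(0,\infty)^n$, define
$$Y(r,b)=r^2\operatorname{diag}(1/b_a)+\|b\|_1-rX_n .$$
Note that $Y(cr,cb)=cY(r,b)$. For a finite positive vector $q$, let $\zeta(q)$ be the ordered eigenvalues of $-Y(\|q\|_2,q)$, followed by $-\infty$.

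Let $q=q(A)$. By rotation invariance, $\xi(A+W^G)$ has the law of $\zeta(q)$. In an eigenbasis of $A$, the matrix $(E-A-W^G)/\gamma$ has the law of
$$Y(r,b)=Y(r,q)+\Delta,\qquad b_a=\frac{q_a}{1+Lq_a},\qquad\Delta=\sum_a\frac{L^2q_a^3}{1+Lq_a}. \tag{5.1}$$
Every positive $q\in\mathbb R^n$ with $\|q\|_3=1$ arises in this way, from $A=-rn^{-1/2}\operatorname{diag}(1/q_a)$.

On the event $\{Y>0\}$, put
$$Q=Y^{-1},\qquad\pi_1=\operatorname{Tr}Q-r^{-2}\|b\|_1,\qquad\pi_k=\operatorname{Tr}Q^k\quad(k\ge2).$$
In this section, $F$ denotes a smooth function of finitely many $\pi_k$ that vanishes unless $(\pi_1,\pi_2,\pi_3)$ lies in a compact set $\mathcal C$. We set $F=0$ outside $\{Y>0\}$, which makes it a smooth function of $Y$. We write $F_j=\partial F/\partial\pi_j$.

We work in one of two regimes.

- **Bounded regime:** $1\le r\le r_0$. Constants may depend on $r_0$.
- **Unbounded regime:** $r\ge1$ is arbitrary, and $\mathcal C\subset\mathcal U:=\{|\pi_3|^{2/3}<\pi_2/10\}$.

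**Lemma 5.1.** Suppose $\|b\|_\infty\le2$. Then
$$\frac{\partial}{\partial b_a}\mathbb EF=c\,b_a+c'\,b_a^2+O_F(b_a^3),$$
where $c$ and $c'$ do not depend on the index $a$, and $|c|,|c'|\le C_F$. The constants are uniform in $n$, $r$ and $b$.

*Proof.* For $k\ge1$, define $u_a(F,k)=r^2\,\mathbb E[F\,(Q^k)_{aa}]$.

*Step 1: $|u_a(F,k)|\le C_{F,k}$.* On the support of $F$, the norm $\|Q\|$ is bounded. This settles the bounded regime. In the unbounded regime, it suffices to bound $r^2\mathbb E[|F|Q_{aa}]$.

Let $Q'$ be the inverse of $Y$ with row and column $a$ removed, and let $g$ be the off-diagonal part of column $a$ of $X_n$. Then $Qe_a=Q_{aa}(1,rQ'g)$. Since $|Qe_a|^2\le\|Q\|Q_{aa}$, we get
$$r^2Q_{aa}\le\|Q\|\,|Q'g|^{-2}.$$
On the support of $F$ we have $\|Q\|^2\le\pi_2/10$. Interlacing then gives
$$T:=\operatorname{Tr}Q'^2\ge0.9\,\pi_2\ge\max(c_F,\,9\|Q'\|^2).$$
The vector $g$ is independent of $Q'$. Let $\sigma_j\le T/9$ be the eigenvalues of $Q'^2$. By concavity of the logarithm,
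$$\mathbb E_g|Q'g|^{-2}\le\int_0^\infty\prod_j(1+2s\sigma_j)^{-1/2}ds\le\int_0^\infty(1+2sT/9)^{-9/2}ds\le C/T .$$
This proves the bound.

*Step 2: a recursion.* Multiply the identity $(YQ^k)_{aa}=(Q^{k-1})_{aa}$ by $F$ and take expectations. Integrate by parts in $X=X_n$, using $dQ=rQ\,dX\,Q$ and
$$\mathbb E\,XZX=\operatorname{Tr}Z+\iota Z,\qquad\mathbb E\,X\operatorname{Tr}(ZX)=(1+\iota)Z$$
for deterministic self-adjoint $Z$. The result is
$$\begin{aligned}\frac{u_a(F,k)}{b_a}={}&\mathbf 1_{k=1}\mathbb EF+\mathbf 1_{k\ge2}\,r^{-2}u_a(F,k-1)+\sum_{j=1}^ku_a(\pi_jF,\,k+1-j)\\&+\iota k\,u_a(F,k+1)+(1+\iota)\sum_jj\,u_a(F_j,\,k+j+1).\end{aligned}$$
Every function on the right belongs to the same class as $F$, and no coefficient depends on $a$. Iterating five times and using Step 1 gives
$$u_a(F,k)=\sum_{m=1}^4c_m(F,k)\,b_a^m+O_{F,k}(b_a^5),$$
with bounded coefficients that do not depend on $a$. The recursion also shows that $c_1(F,k)=\mathbf 1_{k=1}\mathbb EF$, and that for $k\ge2$,
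$$c_2(F,k)=\mathbb E[\pi_kF]+\mathbf 1_{k=2}\,r^{-2}\mathbb EF .$$

*Step 3: cancellation.* Since $\partial Y/\partial b_a=1-r^2b_a^{-2}e_ae_a^*$, we have
$$\frac\partial{\partial b_a}\mathbb EF=\sum_jj\Big(b_a^{-2}u_a(F_j,j+1)-\mathbb E[\pi_{j+1}F_j]-\mathbf 1_{j=1}r^{-2}\mathbb EF_1\Big).$$
Insert the expansion from Step 2. The coefficient $c_1$ vanishes, and $c_2$ cancels the last two terms exactly. What remains has the stated form. ∎

**Lemma 5.2.** Let $b,\tilde b\in(0,\infty)^n$ satisfy $\|b\|_3,\|\tilde b\|_3\le2$ and $\|b-\tilde b\|_\infty\le h\le1$. For the same value of $r$,
$$|\mathbb E_bF-\mathbb E_{\tilde b}F|\le C_F\Big(h^{1/3}+\sum_{p=2,3}\big|\|b\|_p^p-\|\tilde b\|_p^p\big|\Big).$$

*Proof.* Consider a path $b(t)$ from $b$ to $\tilde b$ along which each coordinate is monotone. By Lemma 5.1, the difference is at most $C_F$ times
$$\sum_{p=2,3}\int\Big|\frac d{dt}\sum_ab_a(t)^p\Big|\,dt+\sum_a|b_a^4-\tilde b_a^4| .$$
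The last sum is $O(h)$. To control the integrals, we move the coordinates at independent random times.

Let $\eta=h^{1/3}$ and $\varphi(s)=\min(1,s_+/\eta)$. Let $U_a$ be independent and uniform on $[0,1]$, and set
$$b_a(t)^2=b_a^2+\varphi(t-U_a)(\tilde b_a^2-b_a^2),\qquad0\le t\le1+\eta .$$
Fix $t$ and $p\in\{2,3\}$. The derivatives $\frac d{dt}b_a(t)^p$ are independent. Each is nonzero with probability at most $\eta$ and is bounded by $C|\tilde b_a^2-b_a^2|/\eta$. Their sum therefore has variance at most
$$\frac C\eta\sum_a(\tilde b_a^2-b_a^2)^2\le\frac{Ch}\eta\sum_a(b_a+\tilde b_a)^3\le C\eta^2 .$$

For $p=2$, the mean of the sum is $(\varphi(t)-\varphi(t-1))(\|\tilde b\|_2^2-\|b\|_2^2)$. For $p=3$, the mean equals $\|\tilde b\|_3^3-\|b\|_3^3$ when $t\in[\eta,1]$. At the remaining times, which have total length $2\eta$, it is bounded in modulus by $\sum_a|\tilde b_a^3-b_a^3|\le16$. Averaging over the $U_a$ proves the lemma. ∎

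From now on, finite vectors are identified with sequences by appending zeros.

**Proposition 5.3.** Fix a continuous function $f$ on $[-\infty,\infty]^{\mathbb N}$ and a number $\tau>0$. Fix also one of the two conditions $r_N\to\infty$ or $1\le r_N\le r_0$. There is $h>0$ with the following property. If finite positive vectors $q^N,\tilde q^N$ satisfy
$$\|q^N\|_2=\|\tilde q^N\|_2=r_N,\qquad\|q^N\|_3,\ \|\tilde q^N\|_3\to1,\qquad\limsup_N\|q^N-\tilde q^N\|_\infty<h,$$
then $\limsup_N|\mathbb Ef(\zeta(q^N))-\mathbb Ef(\zeta(\tilde q^N))|\le\tau$.

*Proof.* We may assume the two vectors have equal length. Indeed, append very small positive entries to the shorter one, and rescale it to restore its $\ell^2$ norm. As these entries tend to zero, the new diagonal entries of $Y$ tend to $+\infty$, and $\zeta$ converges in law to its original value.

Fix a large $L$ and define $b,\Delta$ and $\tilde b,\tilde\Delta$ by (5.1). After scaling by a factor tending to one, Section 2 applies to both models.

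On $\Omega$ we have $\pi_2\le C$, and (2.2) gives $\mathbb E[|\pi_1|;\Omega]\le C\gamma\psi N\le C$. If $r_N\to\infty$, then $\kappa\to0$, and (2.1) also gives
$$\pi_2\ge c/L,\qquad\pi_3^{2/3}\le C\theta^2\pi_2\le\pi_2/20 .$$
Thus, with probability at least $1-CL^{-2/3}$, the triple $(\pi_1,\pi_2,\pi_3)$ lies in a compact set depending only on $L$. When $r_N\to\infty$, this set is contained in $\mathcal U$. Choose a smooth cutoff equal to $1$ on it, with support allowed by the regime.

We have $\zeta_k=\Delta-1/\lambda_k(Q)$. As in Lemma 4.1, approximate $f(\zeta)$ uniformly on the support of the cutoff by a polynomial in $\Delta,\pi_3,\pi_4,\dots$.

Each of $\|b\|_2^2$, $\|b\|_3^3$ and $\Delta$ has the form
$$\alpha\|q\|_2^2+\alpha'\|q\|_3^3+\sum_ag(q_a),\qquad|g'(x)|\le C_Lx^3\ \text{ on }[0,2],$$
with $\alpha,\alpha',g$ depending only on $L$. Each therefore differs between the two models by at most $C_Lh+o(1)$. Apply Lemma 5.2 to each monomial in the $\pi_k$, multiplied by the cutoff. The claim follows by choosing first $L$, then the polynomial, and then $h$. ∎

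## 6. Proof of Theorem 3

*Step 1: reference models with $\sigma>0$.* Let $\mathcal Q_0$ be the set of finitely supported $q\in\mathcal Q$ with $\sigma>0$. It is dense in $\mathcal Q$. For $q\in\mathcal Q_0$, define $\nu_q$ by formula (i).

Given $r=r_N\to\infty$, put $k=\lceil(r/\sigma)^6\rceil$ and $n=J+k$, and define $\alpha>0$ by $k\alpha^2=r^2-s_2$. Let
$$\tilde q^N=(q_1,\dots,q_J,\alpha,\dots,\alpha)\in\mathbb R^n. \tag{6.1}$$
Then $\|\tilde q^N\|_2=r$, $\|\tilde q^N\|_3\to1$ and $\tilde q^N\to q$. Moreover,
$$-Y(r,\tilde q^N)=r(X_n+\sqrt nD)-\frac{r^2}\alpha-k\alpha-s_1,\qquad d_j=\frac r{\sqrt n}\Big(\frac1\alpha-\frac1{q_j}\Big).$$
Direct expansion gives
$$rn^{-1/6}\to\sigma,\qquad n^{1/3}(1-d_j)\to\frac\sigma{q_j}-\frac{s_2}{2\sigma^2},$$
$$2r\sqrt n-\frac{r^2}\alpha-k\alpha=-\frac{(r-\alpha\sqrt k)^2}\alpha+o(1)\to-\frac{s_2^2}{4\sigma^3}.$$
By (1.2), $\zeta(\tilde q^N)\Rightarrow\nu_q$.

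*Step 2: the case $r_N\to\infty$.* Apply Proposition 5.3 to two reference sequences with the same $r_N$. It shows that $q\mapsto\int f\,d\nu_q$ is uniformly continuous on $\mathcal Q_0$ for each continuous $f$. Hence $\nu$ extends to a weakly continuous family of probability measures on $\mathcal Q$.

Now let $q^N\to q$ be any sequence of finite positive vectors with $\|q^N\|_3\to1$ and $\|q^N\|_2\to\infty$. Compare it, using Proposition 5.3, with the reference sequence of a nearby point of $\mathcal Q_0$. This gives $\zeta(q^N)\Rightarrow\nu_q$.

*Step 3: reference models with $\sigma=0$.* Let $q$ have $J$ nonzero entries and $s_3=1$. Fix $r>\sqrt{s_2}$, and consider (6.1) with $k\alpha^2=r^2-s_2$ and $k\to\infty$. We claim that $\zeta(\tilde q)\Rightarrow\zeta(q)$. This is the Schur complement argument of [CDF].

Put $\vartheta=r/\sqrt{r^2-s_2}>1$. For fixed $x$, the lower $k\times k$ block of $Y(r,\tilde q)+x$ equals
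$$r\sqrt k\,(z-X_k/\sqrt k),\qquad z=\vartheta+\vartheta^{-1}+\frac{s_1+x}{r\sqrt k}.$$
It is positive definite with probability tending to one. Let $G=(z-X_k/\sqrt k)^{-1}$, and let $m$ be the Stieltjes transform of the semicircle law, normalized so that $m(z)\sim1/z$. The classical estimates for Gaussian matrices outside the spectrum (see [CDF, Appendix]) give
$$\operatorname{Tr}G=km(z)+o_{\mathbb P}(\sqrt k),\qquad k^{-1}\operatorname{Tr}G^2=-m'(z)+o_{\mathbb P}(1).$$
At the point $\vartheta+\vartheta^{-1}$ we have $m=1/\vartheta$ and $m'=-1/(\vartheta^2-1)$.

Let $Z$ be the $k\times J$ off-diagonal block of $X_n$. It is independent of $G$, so the central limit theorem gives
$$rk^{-1/2}Z^*GZ-k\alpha\ \Rightarrow\ -\frac{s_1+x}{\vartheta^2-1}+\frac r{\sqrt{\vartheta^2-1}}X_J',$$
where $X'_J$ is a copy of $X_J$ independent of the upper block. The convergence is joint over finitely many $x$, with the same $X_J'$.

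Since $\vartheta^2/(\vartheta^2-1)=r^2/s_2$, the Schur complement of the lower block converges in law to
$$\frac{r^2}{s_2}\big(Y(\sqrt{s_2},q)+x\big).$$
This limit is almost surely invertible. Hence the numbers of negative eigenvalues converge jointly in law, which proves the claim.

Now let $r\to\infty$ sufficiently slowly with $k$. Step 2 identifies $\nu_q$ with the law of $\zeta(q)$. This is formula (ii).

*Step 4: the case of bounded $r_N$.* Suppose that $q(A_N)\to q$ and $r_N\to r<\infty$. Boundedness in $\ell^2$ implies $\|q\|_3=1$ and $\|q\|_2\le r$.

Let $q^{[J]}$ be the truncation of $q$ to its first $J$ entries, normalized in $\ell^3$. Since $q$ is decreasing, those entries carry at least as large a share of $\sum q_i^3$ as of $\sum q_i^2$. Therefore $\|q^{[J]}\|_2\le\|q\|_2\le r$.

If $\|q^{[J]}\|_2<r$, Step 3 provides a reference sequence with $\ell^2$ norm $r$ and limit law $\nu_{q^{[J]}}$. If $\|q^{[J]}\|_2=r$, use $q^{[J]}$ itself. Rescale the reference by $r_N/r$ and apply Proposition 5.3 in the bounded regime. Letting $J\to\infty$ and using the continuity of $\nu$ gives $\zeta(q(A_N))\Rightarrow\nu_q$.

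Every subsequence has a further subsequence covered by Step 2 or Step 4. This proves the convergence statement.

Finally, each $q\in\mathcal Q_0$ is the limit of the vectors obtained by appending $N-J$ entries equal to $\sigma(N-J)^{-1/3}$. These vectors have $\ell^3$ norm one, so they are of the form $q(A_N)$. A diagonal argument realizes every $q\in\mathcal Q$. ∎
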